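\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=3cm]{geometry}

\newcommand{\E}{\mathrm{E}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\given}{\,|\,}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\bt}{\bar\tau}
\newcommand{\ut}{\underline\tau}
\newcommand{\uM}{\underline M}
\renewcommand{\phi}{\varphi}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{ex}[theorem]{Example}
\newtheorem{cond}{Condition}
\numberwithin{equation}{section}

\title{The exact contraction radius of the adaptive horseshoe posterior}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the normal means model with $p$ signals among $n$ coordinates, the empirical and hierarchical Bayes horseshoe posteriors are known to contract at the square rate $p\log n$. We determine their distance to the truth to first order, separately for each sparse mean vector $\theta_0$. The posterior concentrates near the sphere around $\theta_0$ with square radius $\sum_j\min\{|\theta_0|_{(j)}^2,2\log(en/j)\}$, whenever this number is large compared to $\log n$ and small compared to $n$. It follows that the full posterior attains the minimax risk $2p\log(n/p)$, including the constant, without knowledge of $p$ and without conditions on the size of the signals. It is also sharply minimax over strong and weak $\ell_r$ balls. The results cover the maximum marginal likelihood estimator and the usual hyperpriors, with or without truncation. For priors with tails $|\theta|^{-1-\alpha}$ and $\ell_q$ loss, $\alpha<q\le2$, we show that the constant is multiplied by exactly $\max\{1,\alpha/(q-\alpha)\}$. For quadratic loss the horseshoe therefore has the lightest tails in this family for which the posterior is sharply minimax.
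\end{abstract}

\section{Introduction}
In the sparse normal means problem one observes $Y^n=(Y_1,\ldots,Y_n)$, where
\begin{equation}\label{eq:model}
Y_i=\theta_{0,i}+\varepsilon_i,\qquad i=1,\ldots,n,
\end{equation}
and the $\varepsilon_i$ are independent standard normal variables. Suppose that at most $p_n$ of the means differ from zero, with $p_n\to\infty$ and $p_n/n\to0$. The minimax risk for square Euclidean loss is then $(2+o(1))p_n\log(n/p_n)$ \cite{DJHS}. The \emph{horseshoe prior} \cite{CPS} draws the coordinates independently, given a global parameter $\tau$, according to
\begin{equation}\label{eq:hs}
\theta_i\given\lambda_i,\tau\sim\mathcal N(0,\lambda_i^2\tau^2),\qquad\lambda_i\sim C^+(0,1).
\end{equation}
In practice $\tau$ is either estimated or given a prior.

When $\tau$ may depend on $p_n$, the horseshoe posterior contracts at the minimax rate \cite{PKV}, and its mean attains the minimax constant \cite{GC}. Higher order expansions of the risk of the mean, again for known $p_n$, are given in \cite{Han}. For unknown $p_n$, van der Pas, Szab\'o and van der Vaart \cite[Theorems 3.2 and 3.7]{PSV} proved contraction at the square rate $M_np_n\log n$, for any $M_n\to\infty$. They treat the maximum marginal likelihood estimator (MMLE) on $[1/n,1]$ and hyperpriors supported on this interval. Near-minimax results for wider classes of priors are in \cite{PC}. Recent work on the adaptive horseshoe concerns multiple testing \cite{BCV} and prediction \cite{ZR}.

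Adaptation with the minimax constant is known for several point estimators \cite{ABDJ,JZ09,JZ13,SC}. For full posterior distributions, the minimax order is attained by spike-and-slab priors \cite{CV,CM}, and an oracle rate, up to a constant, by the construction in \cite{BN}. The closest result on constants that we know of is due to Song \cite{Song}. For priors with tails $|\theta|^{-1-\alpha}$ and $\alpha\le\omega/2$, he obtains the radius $(\sqrt{2+\omega}+\sqrt\omega)\sqrt{p_n\log(n/p_n)}$. This approaches the minimax radius only as $\alpha\to0$, whereas the horseshoe has $\alpha=1$. The adaptive version of his result uses a hyperprior that concentrates at zero as $n$ grows, and a bound on the size of the signals.

This paper has three contributions. First, we show that for a draw $\theta$ from the adaptive horseshoe posterior, $\|\theta-\theta_0\|_2^2$ is asymptotically equivalent to
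\begin{equation}\label{eq:R}
R_n(\theta_0)=\sum_{j=1}^n\min\bigl\{|\theta_0|_{(j)}^2,\ 2\log(en/j)\bigr\},
\end{equation}
provided $\log n\ll R_n(\theta_0)\ll n$. Here $|\theta_0|_{(1)}\ge\cdots\ge|\theta_0|_{(n)}$ are the ordered absolute values of the coordinates. No coordinate needs to be exactly zero. Truncation of $\tau$ is not needed either, so the original proposal of \cite{CPS}, with a half-Cauchy prior on $\tau$, is included. Second, we deduce that $M_np_n\log n$ can be replaced by $(2+o(1))p_n\log(n/p_n)$, in risk as well as in probability, and that the posterior is sharply minimax over strong and weak $\ell_r$ balls. Third, we compute the exact constant for other polynomial tails and other losses.

Several ingredients come from earlier work. We approximate the marginal likelihood by a concave function of the form studied by Johnstone and Silverman \cite{JS} for spike-and-slab priors. For the horseshoe, the expected score at a zero mean was computed in \cite[Proposition C.2]{PSV}, and the order of the posterior spread in \cite{PKV,PSVuq}. The location of the MMLE for sufficiently strong signals, with its constant, is studied in \cite{BCV}. The levels $2\log(en/j)$ in \eqref{eq:R} are familiar from false discovery rate thresholding \cite{ABDJ,SC}, and sums of truncated squares serve as a benchmark for soft thresholding in \cite{JZ13}. What drives our results is an exact cancellation between the score equation and the posterior spread.

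Section~\ref{sec:mmle} discusses the MMLE and this cancellation. Section~\ref{sec:contraction} contains the results for the horseshoe, and Section~\ref{sec:general} those for general tails and losses. All proofs are in the appendices.

\subsection{Notation}
We write $\Pi_\tau(\cdot\given Y^n)$ for the posterior distribution of $\theta$ at a fixed $\tau$, and $\Pi(\cdot\given Y^n)$ for the hierarchical posterior. The standard normal density is $\phi$, and $\ell_0[p]$ is the set of vectors in $\RR^n$ with at most $p$ nonzero coordinates. Further, $\|\theta\|_q^q=\sum_i|\theta_i|^q$, $\jb y=1+|y|$, and
$$\zeta_\tau=\sqrt{2\log(1/\tau)},\qquad t(x)=\sqrt{2\log(en/x)},\qquad\tau_n(p)=(p/n)\sqrt{\log(n/p)}.$$
Throughout, $T_n$ is an arbitrary closed interval with $[1/n,1]\subset T_n\subset[0,\infty)$. The value $\tau=0$ corresponds to the point mass at $\theta=0$.

\section{Maximum marginal likelihood estimator}\label{sec:mmle}
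Let $g_\tau$ be the prior density of $\theta_i$ given $\tau$, and let $\psi_\tau=\phi*g_\tau$, with $\psi_0=\phi$. The MMLE $\widehat\tau_n$ is any measurable maximizer over $T_n$ of
\begin{equation}\label{eq:M}
M(\tau)=\sum_{i=1}^n\log L_\tau(Y_i),\qquad L_\tau=\psi_\tau/\phi.
\end{equation}
A maximizer exists, because $M$ is continuous on $[0,\infty)$ and tends to $-\infty$ at infinity. The choice $T_n=[1/n,1]$ gives the estimator of \cite{PSV}, and $T_n=[0,\infty)$ gives the unrestricted MMLE. The next result extends the upper bound in \cite[Theorem 3.1]{PSV} to approximately sparse vectors and to every $T_n$.

\begin{theorem}\label{thm:mmle}
There are positive constants $c,C,\delta$ such that, if $1\le p\le\delta n$ and $R_n(\theta_0)\le2p\log(en/p)$, then
$$P_{\theta_0}\bigl(\widehat\tau_n>C\tau_n(p)\bigr)\le Ce^{-cp}.$$
\end{theorem}
\begin{proof}See Appendix~\ref{app:upper}.\end{proof}

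An upper bound alone cannot give the minimax rate: it allows $\tau=1/n$, at which signals of size $\sqrt{\log n}$ are shrunk to zero. We therefore use the likelihood more closely. The following informal calculation shows what to expect.

Let $a=\sqrt{2/\pi^3}$. A signal whose observation exceeds the threshold $\zeta_\tau$ contributes about $1$ to the score $\tau M'(\tau)$. A zero mean contributes about $-2a\tau/\zeta_\tau$ on average. If $N$ signals exceed the threshold, the score equation therefore reads $2an\tau/\zeta_\tau\approx N$. At a zero mean the posterior second moment of $\theta_i$ is about $2a\tau\zeta_\tau$ on average, so the zero means together add
$$2an\tau\zeta_\tau\approx N\zeta_\tau^2$$
to the loss. A detected signal is estimated accurately, but it raises $\tau$, and in this way it costs $\zeta_\tau^2$. An undetected signal costs $\theta_{0,i}^2$. The two prices agree at the threshold, and the total is $\sum_i\min(\theta_{0,i}^2,\zeta_\tau^2)$, no matter which of the borderline signals are detected.

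\section{Contraction rates}\label{sec:contraction}
In this section the prior is the horseshoe \eqref{eq:hs}, and $Y^n$ follows \eqref{eq:model}.

\subsection{Empirical Bayes}
\begin{theorem}\label{thm:eb}
For every $\eta>0$ there are positive constants $C,\delta,n_0$ such that, for all $n\ge n_0$ and all $\theta_0\in\RR^n$ with $R_n(\theta_0)\le\delta n$,
\begin{equation}\label{eq:main}
\E_{\theta_0}\int\Bigl|\,\|\theta-\theta_0\|_2^2-R_n(\theta_0)\Bigr|\,d\Pi_{\widehat\tau_n}(\theta\given Y^n)\le\eta R_n(\theta_0)+C\log n.
\end{equation}
\end{theorem}
\begin{proof}See Appendix~\ref{app:main}.\end{proof}

The bound is two-sided. If $\log n\ll R_n(\theta_0)\ll n$, then by Markov's inequality the posterior mass of the shell $\{\theta:|\,\|\theta-\theta_0\|_2^2/R_n(\theta_0)-1|\le\eta\}$ tends to one, for every $\eta>0$. The theorem also applies when the unrestricted MMLE can equal zero, so a collapse of the estimator does not harm the risk bound.

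\subsection{Hierarchical Bayes}
Now let $\tau$ have a prior density $\pi_n$ on $T_n$.

\begin{cond}\label{cond:hyper}
There is a constant $A\ge1$ such that $\pi_n\ge n^{-A}$ on $[1/n,1]$, and $\pi_n(\tau')\le A\pi_n(\tau)$ for all $\tau,\tau'\in T_n\cap(0,1]$ with $1/2\le\tau'/\tau\le2$.
\end{cond}

\begin{ex}
The condition holds for the half-Cauchy density on $[0,\infty)$. It also holds for the three hyperpriors on $[1/n,1]$ given as examples in \cite{PSV}: the truncated Cauchy density, the uniform density, and the density proportional to $1/\tau$.
\end{ex}

Condition~\ref{cond:hyper} does not involve $p_n$. It asks for some regularity, and so it neither implies nor follows from the prior mass conditions of \cite{PSV}.

\begin{theorem}\label{thm:hb}
Under Condition~\ref{cond:hyper}, Theorem~\ref{thm:eb} holds with $\Pi(\cdot\given Y^n)$ in place of $\Pi_{\widehat\tau_n}(\cdot\given Y^n)$, with constants that depend only on $\eta$ and $A$.
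\end{theorem}
\begin{proof}See Appendix~\ref{app:main}.\end{proof}

\subsection{Sharp minimaxity}
For $0<r<2$, the strong and weak $\ell_r$ balls of radius $\kappa$ are
$$\Bigl\{\theta:\ n^{-1}\sum_i|\theta_i|^r\le\kappa^r\Bigr\}\qquad\text{and}\qquad\Bigl\{\theta:\ |\theta|_{(j)}\le\kappa(n/j)^{1/r}\text{ for all }j\Bigr\}.$$
We consider the following classes $\Theta_n$ and numbers $r_n^2$.
\begin{itemize}
\item[(a)] $\Theta_n=\ell_0[p_n]$ with $p_n\to\infty$ and $p_n/n\to0$, and $r_n^2=2p_n\log(n/p_n)$.
\item[(b)] $\Theta_n$ is a strong or weak $\ell_r$ ball of radius $\kappa_n\to0$ with $n\kappa_n^r/(\log n)^{r/2}\to\infty$, and $r_n^2=c_rn\kappa_n^r(2\log\kappa_n^{-r})^{1-r/2}$. Here $c_r=1$ for strong balls and $c_r=2/(2-r)$ for weak balls.
\end{itemize}
In each case the minimax risk over $\Theta_n$ for square Euclidean loss is $(1+o(1))r_n^2$; see \cite{DJHS,DJ,Joh} and the summary in \cite[Section 2]{JZ13}.

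\begin{corollary}\label{cor:minimax}
Let $\Pi_n$ be the posterior distribution in Theorem~\ref{thm:eb} or in Theorem~\ref{thm:hb}. In cases {\rm(a)} and {\rm(b)},
$$\sup_{\theta_0\in\Theta_n}\E_{\theta_0}\int\|\theta-\theta_0\|_2^2\,d\Pi_n(\theta)=(1+o(1))\,r_n^2,$$
and, for every $\eta>0$,
$$\sup_{\theta_0\in\Theta_n}\E_{\theta_0}\Pi_n\bigl(\theta:\|\theta-\theta_0\|_2\ge(1+\eta)r_n\bigr)\to0.$$
The posterior mean also has maximal risk $(1+o(1))r_n^2$.
\end{corollary}
\begin{proof}See Appendix~\ref{app:cor}.\end{proof}

Case (a) contains the full sparsity range of \cite{PSV}. For $p_n=n/\log n$, for instance, the square radius drops from $M_nn$ to $(2+o(1))n\log\log n/\log n$. For bounded $p_n$ the remainder in \eqref{eq:main} is of the same order as the main term, and we obtain the minimax order $\log n$ but no constant.

\section{Other tails and other losses}\label{sec:general}
The cancellation of Section~\ref{sec:mmle} depends on the tails of the prior. To see how, we replace the horseshoe by a density $g$ of the following type.

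\begin{cond}\label{cond:g}
The probability density $g$ is even, and it is positive and nonincreasing on $(0,\infty)$. For some $\alpha\in(0,2)$ and $a,\beta>0$,
$$g(\theta)=a\theta^{-1-\alpha}\bigl(1+O(\theta^{-\beta})\bigr)\quad(\theta\to\infty),\qquad g(\theta)=O(\theta^{\beta-1})\quad(\theta\downarrow0).$$
\end{cond}

We set $g_\tau(\theta)=\tau^{-1/\alpha}g(\tau^{-1/\alpha}\theta)$, so that the tails of $g_\tau$ are proportional to $\tau$. The MMLE and the hierarchical posterior are defined as before. Condition~\ref{cond:hyper} holds, for example, if the scale $\tau^{1/\alpha}$ has a half-Cauchy prior.

\begin{ex}\label{ex:hs}
The substitution $v=|\theta|/\lambda$ shows that the horseshoe density at $\tau=1$ is
$$g(\theta)=\frac2\pi\int_0^\infty\frac{v\phi(v)}{v^2+\theta^2}\,dv.$$
Hence $\theta^2g(\theta)=\sqrt{2/\pi^3}+O(\theta^{-2})$. Also $g(\theta)=O(|\theta|^{-1/2})$, because $v^2+\theta^2\ge v^{3/2}|\theta|^{1/2}$. Condition~\ref{cond:g} thus holds with $\alpha=1$. It also holds for Student's density with $\alpha$ degrees of freedom, and for the generalized double Pareto density $(\alpha/2)(1+|\theta|)^{-1-\alpha}$.
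\end{ex}

For $\alpha<q\le2$ put
$$\rho=\frac{\alpha}{q-\alpha},\qquad R_{n,q}(\theta_0)=\sum_{j=1}^n\min\bigl\{|\theta_0|_{(j)},\,t(j)\bigr\}^q.$$
Let $\PP$ and $\EE$ refer to the following joint law of $(Y^n,\tau,\theta)$. The data follow \eqref{eq:model}. Given the data, $\tau$ is either the MMLE or a draw from its posterior distribution under a hyperprior that satisfies Condition~\ref{cond:hyper}. Given both, $\theta$ is drawn from $\Pi_\tau(\cdot\given Y^n)$.

\begin{theorem}\label{thm:general}
Assume Condition~\ref{cond:g}, and let $\alpha<q\le2$. For every $\eta>0$ there are positive constants $C,\delta,n_0$, depending only on $\eta,g,q,A$, with the following property. If $n\ge n_0$ and $R:=R_{n,q}(\theta_0)\le\delta n$, then there is a function $\Delta$ of $(Y^n,\tau)$ with values in $[0,R]$ such that
$$\EE\Bigl|\,\|\theta-\theta_0\|_q^q-R-(\rho-1)\Delta\Bigr|\le\eta R+C(\log n)^{q/2}.$$
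\end{theorem}
\begin{proof}See Appendix~\ref{app:main}.\end{proof}

The variable $\Delta$ is the part of $R$ that belongs to the detected signals. It drops out precisely when $q=2\alpha$. Both of its extreme values occur asymptotically, which gives the exact maximal risk.

\begin{corollary}\label{cor:general}
In the setting of Theorem~\ref{thm:general}, if $p_n\to\infty$ and $p_n/n\to0$, then
$$\sup_{\theta_0\in\ell_0[p_n]}\EE\|\theta-\theta_0\|_q^q=(1+o(1))\max\Bigl\{1,\frac\alpha{q-\alpha}\Bigr\}\,p_n\bigl(2\log(n/p_n)\bigr)^{q/2}.$$
\end{corollary}
\begin{proof}See Appendix~\ref{app:cor}.\end{proof}

For $1\le q\le2$ the minimax risk is asymptotic to $p_n(2\log(n/p_n))^{q/2}$ \cite{DJ,Zhang}. Within our class, the adaptive posterior is therefore sharply minimax if and only if $\alpha\le q/2$. This means $\alpha\le1$ for quadratic loss and $\alpha\le1/2$ for $\ell_1$ loss; there is no need to let $\alpha$ tend to zero. For the horseshoe and $1<q<2$ the minimax risk is exceeded by the factor $1/(q-1)$. We do not treat the cases $\alpha\ge q$ and $q>2$.

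\appendix
\section{Proofs of the results about the global parameter}
All appendices are in the setting of Theorem~\ref{thm:general}. Condition~\ref{cond:g} remains valid when $\beta$ is decreased, so we assume $\beta<\min(q-\alpha,\alpha/2)$ and put $\gamma=\beta/\alpha<1/2$. Define
\begin{align*}
B(y)&=a\int_{|\theta|>1}e^{\theta y-\theta^2/2}|\theta|^{-1-\alpha}\,d\theta,& w_\tau&=\frac{\tau B}{1+\tau B},\\
b(y)&=a\int\bigl(\cosh(\theta y)e^{-\theta^2/2}-1\bigr)|\theta|^{-1-\alpha}\,d\theta,& m_\tau&=\frac{\tau b}{1+\tau b},\\
V(y)&=a\int e^{\theta y-\theta^2/2}|\theta|^{q-1-\alpha}\,d\theta,& u_\tau&=\frac{\tau V}{1+\tau B}.
\end{align*}
These functions are even, and $B$ and $b$ increase with $|y|$. The weight $w_\tau$ increases with $\tau$, and $w_{2\tau}\le2w_\tau$. Lemma~\ref{lem:onedim} shows that, for $\tau$ below a constant $\tau^\circ$, the functions $w_\tau$, $m_\tau$ and $u_\tau$ approximate the posterior probability of $|\theta_i|>1$, the score, and the posterior mean of $|\theta_i|^q$. The lemmas of Appendix~\ref{app:lemmas} do not depend on the other appendices, apart from definitions. We write $\E_\mu f$ for the mean of $f$ under $\mathcal N(\mu,1)$.

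The function $x\mapsto xt(x)^q$ is strictly increasing on $(0,n]$. For $R=R_{n,q}(\theta_0)\le n$, define $k\in[1,n]$, $t$ and $h_i$ by
\begin{equation}\label{eq:k}
k\,t(k)^q=\max\{R,t(1)^q\},\qquad t=t(k),\qquad h_i=\min(|\theta_{0,i}|,t)^q.
\end{equation}
Then $t\to\infty$ as $n\to\infty$ and $R/n\to0$. From now on $t$ is assumed to be large, and $o(1)$ denotes a quantity that tends to zero as $t\to\infty$, uniformly in $n$ and $\theta_0$. Constants $c,C>0$, and those implicit in $\lesssim$, do not depend on $n$ or $\theta_0$. By Lemma~\ref{lem:oracle},
\begin{equation}\label{eq:h}
R-2kt^{q-2}\le\sum_ih_i\le R\le kt^q,\qquad\text{and hence}\qquad\sum_i\min(\theta_{0,i}^2,t^2)\le kt^2.
\end{equation}
For a constant $K\ge2$, to be fixed in Lemma~\ref{lem:upper}, set
$$\bt=Kkt^\alpha/n,\qquad\nu(x)=nx\zeta_x^{-\alpha},\qquad S_x=\{i:|\theta_{0,i}|>\zeta_x/4\},\qquad S=S_{\bt}.$$
Since $k/n=e^{1-t^2/2}$, we have $\zeta_{\bt}\le t$, $\zeta_{\bt}\sim t$, $\nu(\bt)\sim Kk$, and $\bt^{\,c}e^t\to0$ for every $c>0$. Also $\bt\ge2/n$.

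\begin{lemma}\label{lem:sums}
Let $\bt\le x\le\tau^\circ$. Then $\nu(x)\ge Kk$, and the following bounds hold with constants that do not depend on $K$.
\begin{itemize}
\item[(i)] $|S_x|\lesssim\nu(x)/K$.
\item[(ii)] $|\sum_i\EE f(Y_i)-n\E_0f|\lesssim\nu(x)/K$ for every even $f$ with $|f|\le w_x$.
\item[(iii)] $\sum_i\EE w_x(Y_i)\lesssim nx$ and $\sum_i\EE w_x^2(Y_i)\lesssim\nu(x)$.
\item[(iv)] $\sum_{i\notin S_x}\EE\jb{Y_i}^rw_x(Y_i)\lesssim\nu(x)\zeta_x^r$ for $r\in\{q,2q\}$.
\end{itemize}
In particular $|S|\lesssim k$ once $K$ has been fixed.
\end{lemma}
\begin{proof}
Both $\nu(x)$ and $\nu(x)\zeta_x^2$ increase on $(0,1/e]$. Hence $\nu(x)\ge Kk$ and $\nu(x)\zeta_x^2\ge Kkt^2/2$. As $\zeta_x\le t$, \eqref{eq:h} gives
$$\zeta_x^2|S_x|/16+\sum_{i\notin S_x}\theta_{0,i}^2\le kt^2\le2\nu(x)\zeta_x^2/K.$$
This proves (i). By Lemma~\ref{lem:shift}, replacing the means outside $S_x$ by zero changes each sum in (ii)--(iv) by at most $Cx^{1/4}\nu(x)\zeta_x^2/K\lesssim\nu(x)/K$. In (ii) and (iii) each term with $i\in S_x$ is bounded by one in absolute value. Now apply Lemma~\ref{lem:null}.
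\end{proof}

\subsection{Two comparison inequalities}
The next lemma is all that we use about the way $\tau$ is chosen. Let $\uM(x)=\inf_{x\le s\le2x}M(s)$.

\begin{lemma}\label{lem:compare}
For $1/n\le x\le1/2$ and $1/2\le s\le2$,
\begin{gather}
\EE\,e^{\uM(x)-M(\tau)}\le n^{A+1},\label{eq:global}\\
\EE\,e^{M(s\tau)-M(\tau)}\1\{\tau\le1/2,\ s\tau\in T_n\}\le2A.\label{eq:local}
\end{gather}
\end{lemma}
\begin{proof}
For the MMLE both integrands are at most one. In the hierarchical case $\tau$ has conditional density $e^M\pi_n/I$ given $Y^n$, where $I=\int e^M\pi_n\ge e^{\uM(x)}xn^{-A}$. As the conditional mean of $e^{-M(\tau)}$ is $1/I$, we obtain \eqref{eq:global}. The substitution $v=s\tau$ and the inequality $\pi_n(v/s)\le A\pi_n(v)$ bound the conditional mean in \eqref{eq:local} by $A/s$.
\end{proof}

For $\tau\le1/2$, the requirement $s\tau\in T_n$ is met if $s\ge1$, and also if $\tau\ge2/n$.

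\subsection{Upper bounds and proof of Theorem~\ref{thm:mmle}}\label{app:upper}
Put $\Lambda(\tau)=1+\log\max(\tau,1)$.

\begin{lemma}\label{lem:large}
For every fixed $\tau_*\in(0,1)$ there is $c>0$ with $\EE\Lambda(\tau)^2\1\{\tau>\tau_*\}\lesssim e^{-cn}$.
\end{lemma}
\begin{proof}
We claim that, for some $d>0$,
\begin{equation}\label{eq:hell}
\E_\mu L_x^{1/2}\le\exp\{-d\Lambda(x)+C\mu^2\},\qquad x\ge\tau_*,\quad|\mu|\le1.
\end{equation}
The left side equals $\int\sqrt{\psi_x\phi}\,\cosh(\mu y)e^{-\mu^2/2}\,dy$. By Lemma~\ref{lem:onedim}(v) it is $O(x^{-\gamma/2})$, which settles all $x$ beyond some constant. On the remaining compact interval, $\int\sqrt{\psi_x\phi}$ is continuous in $x$ and smaller than one. By \eqref{eq:cosh} the factor involving $\mu$ changes this integral by $O(\mu^2)$. This proves \eqref{eq:hell}.

Choose a constant $\tau_0\in(0,1/2)$ so small that $\log L_s\ge-d/4$ for $s\le2\tau_0$, which is possible by Lemma~\ref{lem:onedim}(i). By part (v) of that lemma, $\log(L_x/L_s)\le C\Lambda(x)$ for $x\ge\tau_*$ and $s\in[\tau_0,2\tau_0]$. Let $J=\{i:|\theta_{0,i}|\le1\}$. By \eqref{eq:h}, $n-|J|+\sum_{i\in J}\theta_{0,i}^2\le kt^2=o(n)$.

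Let $x_j=\tau_*e^{j\alpha d/4}$. Since $x^{1/\alpha}g_x(\theta)$ is nondecreasing in $x$, we have $M(x)\le M(x_j)+nd/4$ for $x\in(x_{j-1},x_j]$. For these $x$ it follows that
$$M(x)-\uM(\tau_0)\le X_j:=\sum_{i\in J}\log L_{x_j}(Y_i)+nd/2+C(n-|J|)\Lambda(x_j).$$
By \eqref{eq:hell} and independence, $\EE e^{X_j/2}\le e^{-dn\Lambda(x_j)/2}$ for large $t$. Therefore $X=\sup_{j\ge1}\{X_j+dn\Lambda(x_j)/2\}$ satisfies $\EE e^{X/2}\le\sum_je^{-dn\Lambda(x_j)/4}\lesssim1$. On $\{\tau>\tau_*\}$ we have $dn\Lambda(\tau)/2\le X+\uM(\tau_0)-M(\tau)$. The Cauchy--Schwarz inequality and \eqref{eq:global} now give
$$\EE\,e^{dn\Lambda(\tau)/8}\1\{\tau>\tau_*\}\lesssim n^{(A+1)/4}.$$
As $\Lambda^2\lesssim e^{-dn/16}e^{dn\Lambda/8}$, the lemma follows.
\end{proof}

\begin{lemma}\label{lem:upper}
There are constants $K\ge2$ and $\tau_*>0$ such that $\PP(\tau>x)\lesssim e^{-c\nu(x)}$ for $\bt\le x\le\tau_*$, and
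$$\EE\bigl(\|\theta-\theta_0\|_q^q+kt^q\bigr)\1\{\tau>\bt\}\lesssim t^q.$$
\end{lemma}
\begin{proof}
Let $\bt\le x\le\tau_*\le\tau^\circ/2$, and write $D(s)=\sum_im_s(Y_i)$. The function $s\mapsto\sum_i\log(1+sb(Y_i))$ is concave, with derivative $D(s)/s$. By Lemma~\ref{lem:onedim}(i), for $s\in(x,2x]$,
\begin{equation}\label{eq:half}
M(s)-M(s/2)\le\frac sxD(x/2)+C_1x^\gamma\sum_iw_x(Y_i).
\end{equation}
Let $H=D(x/2)+C_1x^\gamma\sum_iw_x(Y_i)$. If $H<0$, then $D(x/2)<0$ and the right side of \eqref{eq:half} is at most $H$. By Lemmas~\ref{lem:sums} and~\ref{lem:null},
$$\EE H\le\nu(x)\bigl\{-a/\alpha+e(x)+C/K+Cx^\gamma\zeta_x^\alpha\bigr\},$$
where $e(x)\to0$ as $x\to0$. Fix $K$ large and $\tau_*$ small, so that $\EE H\le-2c_1\nu(x)$ with $c_1=a/(4\alpha)$. The variable $H$ is a sum of independent, uniformly bounded terms, and its variance is $O(\nu(x))$ by Lemma~\ref{lem:sums}(iii). Bernstein's inequality gives $\PP(H>-c_1\nu(x))\le e^{-c\nu(x)}$. If $H\le-c_1\nu(x)$ and $\tau\in(x,2x]$, then $M(\tau/2)-M(\tau)\ge c_1\nu(x)$. By \eqref{eq:local} and Markov's inequality we conclude that
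\begin{equation}\label{eq:block}
\PP(x<\tau\le2x)\lesssim e^{-c\nu(x)}.
\end{equation}
Since $\nu(2x)\ge2\nu(x)$ and $1\le\nu(x)\le n$, summation over dyadic blocks and Lemma~\ref{lem:large} give the first assertion.

On $\{x<\tau\le2x\}$, Lemma~\ref{lem:onedim}(iv) and (v) bound $\EE(\|\theta-\theta_0\|_q^q\given Y^n,\tau)$ by a multiple of
$$\sum_{i\in S_x}\bigl(\zeta_x^q+|\varepsilon_i|^q\bigr)+\sum_{i\notin S_x}\bigl(h_i+\jb{Y_i}^qw_x(Y_i)\bigr).$$
By Lemma~\ref{lem:sums} and \eqref{eq:h}, the $L^2$ norm of this variable is $O(\nu(x)t^q)$. Also $kt^q\le\nu(x)t^q$. By Cauchy--Schwarz and \eqref{eq:block}, the block contributes at most $Ct^q\nu(x)e^{-c\nu(x)/2}$ to the expectation in the lemma. The sum over $x=2^j\bt\le\tau_*$ is $O(t^q)$.

On $\{\tau>\tau_*\}$ the conditional mean of $\|\theta-\theta_0\|_q^q+kt^q$ is at most $C(n\Lambda(\tau)+\sum_i\varepsilon_i^2)$, by Lemma~\ref{lem:onedim}(v). By Cauchy--Schwarz and Lemma~\ref{lem:large}, this event contributes $O(ne^{-cn/2})$.
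\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mmle}]
Take $\alpha=1$ and $q=2$. The assumption implies $k\le p$. For small $\delta$ the number $x=Kp\,t(p)/n$ lies in $[\bt,\tau_*]$ and satisfies $x\le2K\tau_n(p)$ and $\nu(x)\ge p$. Apply Lemma~\ref{lem:upper}.
\end{proof}

\subsection{The balance equation}
From now on $K$ is fixed, and $\Omega=\{\tau\le\bt\}$. Put
$$N(s)=\frac{2a}\alpha\,ns\,t^{-\alpha},\qquad W_i=w_\tau(Y_i).$$

\begin{lemma}\label{lem:uniform}
Both of
$$\sup_{0\le s\le\bt}\Bigl|\sum_{i\notin S}m_s(Y_i)+N(s)\Bigr|\qquad\text{and}\qquad\sup_{0\le s\le\bt}\Bigl|t^{-q}\sum_{i\notin S}u_s(Y_i)-\rho N(s)\Bigr|$$
have expectation at most $o(k)+C\sqrt k$.
\end{lemma}
\begin{proof}
Fix a real number $r$. Writing $s=\bt e^{-z}$, so that $\zeta_s^2=\zeta_{\bt}^2+2z$, we see that
\begin{equation}\label{eq:slow}
\sup_{0<s\le\bt}s|\zeta_s^r-t^r|=o(\bt t^r),\qquad\int_0^{\bt}(s\zeta_s^r)^{1/2}\,\frac{ds}s\lesssim(\bt t^r)^{1/2}.
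\end{equation}
For $i\notin S$ and $s\le\bt$ we have $|\theta_{0,i}|\le\zeta_s/4$. Moreover $\sum_{i\notin S}\theta_{0,i}^2\le kt^2$ and $|S|=o(n)$. By Lemmas~\ref{lem:null} and~\ref{lem:shift} and the first part of \eqref{eq:slow}, the means of $\sum_{i\notin S}m_s(Y_i)$ and $t^{-q}\sum_{i\notin S}u_s(Y_i)$ are $-N(s)+o(k)$ and $\rho N(s)+o(k)$, uniformly in $s\le\bt$.

Let $G(s)$ be either of these two sums minus its mean. Then $G(0)=0$, and so
$$\EE\sup_{s\le\bt}|G(s)|\le\int_0^{\bt}\bigl\{\operatorname{var}(sG'(s))\bigr\}^{1/2}\,\frac{ds}s.$$
We have $|s\,\partial_sm_s|=|m_s(1-m_s)|\lesssim w_s$ and $0\le s\,\partial_su_s\le u_s\lesssim\jb y^qw_s$. By the same two lemmas, the variance is bounded in both cases by a multiple of
$$ns\bigl(\zeta_s^{-\alpha}+t^{-2q}\zeta_s^{2q-\alpha}\bigr)+kt^2s^{1/4}.$$
By the second part of \eqref{eq:slow}, the integral is $O(\sqrt k)$.
\end{proof}

\begin{lemma}\label{lem:balance}
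$\EE\,\1_\Omega\bigl|N(\tau)-\sum_{i\in S}W_i\bigr|\le o(k)+C\sqrt k$.
\end{lemma}
\begin{proof}
Let $D=\sum_{i=1}^nm_\tau(Y_i)$ and $s=1\pm\epsilon$, with $0<\epsilon\le1/2$. We have $(1+s\tau b)/(1+\tau b)=1\pm\epsilon m_\tau$, and $\log(1+z)\ge z-z^2$ for $z\ge-1/2$. By Lemma~\ref{lem:onedim}(i) and (ii), on $\Omega$,
$$\pm\epsilon D\le M(s\tau)-M(\tau)+C\epsilon^2\sum_iw_{\bt}^2(Y_i)+C\bt^\gamma\sum_iw_{\bt}(Y_i).$$
By \eqref{eq:local}, the positive part of $M(s\tau)-M(\tau)$ has bounded expectation on $\Omega$ for the upper sign, and on $\Omega\cap\{\tau\ge2/n\}$ for the lower sign. If $\tau<2/n$, then $D\ge-Cn\tau\ge-2C$ by Lemma~\ref{lem:onedim}(ii). With Lemma~\ref{lem:sums}(iii) we obtain
$$\EE\,\1_\Omega|D|\lesssim\epsilon k+(1+kt^\alpha\bt^\gamma)/\epsilon.$$
For $\epsilon=\min(1/2,\,k^{-1/2}+t^{-1})$ the right side is $o(k)+O(\sqrt k)$. Finally, on $\Omega$,
$$D=\sum_{i\notin S}m_\tau(Y_i)+\sum_{i\in S}W_i+O(k\bt^\gamma),$$
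by Lemma~\ref{lem:onedim}(ii). Now apply Lemma~\ref{lem:uniform}.
\end{proof}

\subsection{Missed signals}
We do not need a lower bound on $\tau$. Instead we show that the loss from missed signals above the level $t$ is controlled by a loss in marginal likelihood.

\begin{lemma}\label{lem:missed}
$\EE\sum_{i\in S}(1-W_i)(\theta_{0,i}^2-t^2)_+\lesssim kt+t^2$.
\end{lemma}
\begin{proof}
Let $\ut=k/n$ and $B_i=B(Y_i)$, and put
$$G_i=\1\{\tau\le\ut\}\log\frac{1+\ut B_i}{1+\tau B_i}.$$
Suppose that $\tau\le\ut\le s\le2\ut$. By Lemma~\ref{lem:onedim}(i), $\log(L_s/L_\tau)(Y_i)$ is at least $G_i-C$. As $b\ge b(0)$, it is also at least $-C\ut-C\bt^\gamma w_{\bt}(Y_i)$. We use the first bound for $i\in S$ and the second for $i\notin S$, and find
$$\sum_{i\in S}G_i\le\bigl(\uM(\ut)-M(\tau)\bigr)_++Ck+C\bt^\gamma\sum_iw_{\bt}(Y_i).$$
This is trivially true for $\tau>\ut$ as well. By \eqref{eq:global}, Jensen's inequality and Lemma~\ref{lem:sums}(iii),
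\begin{equation}\label{eq:G}
\EE\sum_{i\in S}G_i\lesssim k+\log n\lesssim k+t^2,
\end{equation}
where the last step uses $\log n\le t^2/2+\log k$.

Since $1-W_i=1/(1+\tau B_i)$ and $\log(1+z)\le1+z$ for $z\ge0$,
\begin{equation}\label{eq:WG}
(1-W_i)\log(1+\ut B_i)\le G_i+1.
\end{equation}
By Lemma~\ref{lem:onedim}, $\log(\ut B(y))\ge(y^2-t^2)/2-3\log\jb y-C$. If $|y|\ge t\ge6$, then $3\log\jb y\le3\log\jb t+(y^2-t^2)/4$. Hence, for all $y$,
$$(y^2-t^2)_+\le4\log(1+\ut B(y))+C\log t.$$
Finally, $|\theta_{0,i}|\le t+(|Y_i|-t)_++|\varepsilon_i|$ implies
$$(\theta_{0,i}^2-t^2)_+\le2(Y_i^2-t^2)_++2t|\varepsilon_i|+2\varepsilon_i^2.$$
Combine the last two displays with \eqref{eq:WG}, \eqref{eq:G} and $|S|\lesssim k$.
\end{proof}

\section{Proofs of the contraction results}
\subsection{Proof of Theorems~\ref{thm:eb}, \ref{thm:hb} and~\ref{thm:general}}\label{app:main}
By Example~\ref{ex:hs}, the first two theorems are the case $\alpha=1$, $q=2$ of Theorem~\ref{thm:general}, in which $\rho=1$. To prove the latter, define
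\begin{equation}\label{eq:Delta}
\Delta=\1_\Omega\sum_{i\in S}W_ih_i.
\end{equation}
By \eqref{eq:h}, $0\le\Delta\le R$. We write $U\approx U'$ if $\EE\,\1_\Omega|U-U'|\le(o(k)+C\sqrt k)\,t^q$.

\medskip\noindent\emph{Step 1: separating the small means from the posterior spread.} We claim that
\begin{equation}\label{eq:step1}
\sum_{i\notin S}|\theta_i-\theta_{0,i}|^q\approx\sum_{i\notin S}h_i+\sum_{i\notin S}|\theta_i|^q.
\end{equation}
For $i\notin S$ we have $h_i=|\theta_{0,i}|^q$. For $0<q\le2$,
$$\bigl||x-z|^q-|x|^q-|z|^q\bigr|\lesssim|x|^{q/2}|z|^{q/2},$$
as is seen by reducing to $|x|\le z=1$. By Lemmas~\ref{lem:onedim}(iv), \ref{lem:null} and~\ref{lem:shift}, for $i\notin S$,
$$\EE\,\1_\Omega|\theta_i|^{q/2}\lesssim\EE\bigl[\bt^{(1+\gamma)/2}e^{|Y_i|}+\jb{Y_i}^2w_{\bt}(Y_i)\bigr]\lesssim\bt^{(1+\gamma)/2}e^t+\theta_{0,i}^2\bt^{1/4}.$$
By Cauchy--Schwarz and \eqref{eq:h}, the expected error in \eqref{eq:step1} is therefore at most a multiple of
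$$(nkt^q)^{1/2}\bt^{(1+\gamma)/2}e^t+kt^3\bt^{1/4}\lesssim kt^2\bt^{\gamma/2}e^t+kt^3\bt^{1/4}=o(k).$$

\medskip\noindent\emph{Step 2: the posterior spread.} We claim that
\begin{equation}\label{eq:step2}
\sum_{i\notin S}|\theta_i|^q\approx\sum_{i\notin S}u_\tau(Y_i)\approx\rho t^qN(\tau)\approx\rho t^q\sum_{i\in S}W_i\approx\rho\Delta.
\end{equation}
Given $(Y^n,\tau)$ the $\theta_i$ are independent. On $\Omega$, by Lemma~\ref{lem:onedim}(iv), the conditional variance of the first sum is at most $C\sum_{i\notin S}\jb{Y_i}^{2q}w_{\bt}(Y_i)$. Its conditional mean differs from the second sum by at most $C\bt^\gamma\sum_{i\notin S}\jb{Y_i}^qw_{\bt}(Y_i)$. By Lemma~\ref{lem:sums}(iv) these bounds have expectations $O(kt^{2q})$ and $o(kt^q)$, which proves the first relation. The second and third are Lemmas~\ref{lem:uniform} and~\ref{lem:balance}.

For the last relation fix $\epsilon\in(0,1)$. If $|\theta_{0,i}|>(1-\epsilon)t$, then $t^q-h_i\le2\epsilon t^q$. If $|\theta_{0,i}|\le(1-\epsilon)t$, then
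\begin{equation}\label{eq:below}
\EE\,\1_\Omega W_i\le\PP(|\varepsilon_i|>\epsilon t/2)+\bt B\bigl((1-\epsilon/2)t\bigr)=o(1).
\end{equation}
Thus $\EE\,\1_\Omega\sum_{i\in S}W_i(t^q-h_i)\lesssim(\epsilon+o(1))kt^q$, and $\epsilon$ is arbitrary.

\medskip\noindent\emph{Step 3: the large means.} With $Z_i=\1\{|\theta_i|>1\}$, we claim that
\begin{equation}\label{eq:step3}
\sum_{i\in S}|\theta_i-\theta_{0,i}|^q\approx\sum_{i\in S}(1-Z_i)h_i\approx\sum_{i\in S}h_i-\Delta.
\end{equation}
Let $i\in S$, so that $|\theta_{0,i}|\ge t/8$. If $Z_i=1$, we use $|\theta_i-\theta_{0,i}|^q\lesssim1+(\theta_i-Y_i)^2+\varepsilon_i^2$. If $Z_i=0$, then $|\theta_i-\theta_{0,i}|^q=|\theta_{0,i}|^q(1+O(1/t))$, and so
$$\bigl||\theta_i-\theta_{0,i}|^q-h_i\bigr|\lesssim t^{q-1}+(|\theta_{0,i}|^q-t^q)_+\le t^{q-1}+t^{q-2}(\theta_{0,i}^2-t^2)_+.$$
We also have $\theta_{0,i}^2\jb{Y_i}^{-2}\lesssim1+\varepsilon_i^2$. By Lemma~\ref{lem:onedim}(iii), on $\Omega$ the conditional mean of $\bigl||\theta_i-\theta_{0,i}|^q-(1-Z_i)h_i\bigr|$ given $(Y^n,\tau)$ is at most a multiple of
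$$1+\varepsilon_i^2+t^{q-1}+t^{q-2}(1-W_i)(\theta_{0,i}^2-t^2)_+.$$
By Lemma~\ref{lem:missed}, the sum over $S$ has expectation $O(k+kt^{q-1}+t^q)$. This proves the first relation in \eqref{eq:step3}. The $Z_i$ are conditionally independent, with conditional means $W_i+O(\bt^\gamma)$ on $\Omega$, by Lemma~\ref{lem:onedim}(iii). Since $h_i\le t^q$ and $|S|\lesssim k$, the second relation follows.

\medskip\noindent\emph{Step 4: conclusion.} Adding \eqref{eq:step1}, \eqref{eq:step2} and \eqref{eq:step3}, and using \eqref{eq:h}, we obtain $\|\theta-\theta_0\|_q^q\approx R+(\rho-1)\Delta$. By Lemma~\ref{lem:upper} the complement of $\Omega$ contributes $O(t^q)$. Hence
\begin{equation}\label{eq:final}
\EE\Bigl|\,\|\theta-\theta_0\|_q^q-R-(\rho-1)\Delta\Bigr|\le\bigl(o(k)+C\sqrt k\bigr)t^q.
\end{equation}
For small $\delta$ and large $n_0$ the term $o(k)$ is at most $\eta k/2$, while $C\sqrt k\le\eta k/2+C^2/(2\eta)$. The theorem follows, because $kt^q\le R+t(1)^q$ and $t^q\le t(1)^q\lesssim(\log n)^{q/2}$.\qed

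\subsection{Proof of Corollaries~\ref{cor:minimax} and~\ref{cor:general}}\label{app:cor}
We use that $x_n\log(n/x_n)/\log n\to\infty$ whenever $x_n\to\infty$ and $x_n/n\to0$. This follows from the monotonicity of $x\log(n/x)$ on $[1,n/e]$. Lemma~\ref{lem:oracle} with $x=p_n$ gives
\begin{equation}\label{eq:Rl0}
\sup_{\theta_0\in\ell_0[p_n]}R_{n,q}(\theta_0)\le(1+o(1))\,p_nt(p_n)^q.
\end{equation}

\begin{proof}[Proof of Corollary~\ref{cor:minimax}]
We show that $\sup_{\Theta_n}R_n\le(1+o(1))r_n^2$ and $\log n\ll r_n^2\ll n$. In case (a) this follows from \eqref{eq:Rl0}. In case (b) let $\lambda^2=2\log\kappa_n^{-r}$ and $x=n\kappa_n^r\lambda^{-r}$. Then $x\to\infty$, $x/n\to0$, $t(x)\sim\lambda$ and $r_n^2=c_rx\lambda^2$, so that $\log n\ll r_n^2\ll n$. For $s>0$, the sum $\sum_i\min(\theta_{0,i}^2,s^2)$ is at most $n\kappa_n^rs^{2-r}$ on the strong ball. On the weak ball it is at most
$$\int_0^\infty\min\bigl\{\kappa_n^2(n/z)^{2/r},s^2\bigr\}\,dz=\frac2{2-r}\,n\kappa_n^rs^{2-r}.$$
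Lemma~\ref{lem:oracle} and the choice $s=t(x)$ give the bound on $R_n$.

The left side of \eqref{eq:main} is therefore $o(r_n^2)$, uniformly on $\Theta_n$, for both posteriors. This gives the upper bound on the risk and, by Markov's inequality, the contraction statement. By Jensen's inequality the risk of the posterior mean is at most the risk of the posterior. Its maximum is at least the minimax risk, which gives the matching lower bounds.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:general}]
The upper bound follows from Theorem~\ref{thm:general} and \eqref{eq:Rl0}. For the lower bound we use two vectors with exactly $p_n$ equal nonzero coordinates. For both of them, \eqref{eq:k} gives $k\asymp p_n$ and $t\sim t(p_n)$, and the right side of \eqref{eq:final} is $o(R)$.

First let the common value be $2t(1)$. Then $S$ is the support, $h_i=t^q$ on $S$, and $R\sim p_nt^q$. Lemma~\ref{lem:missed} gives $\EE\sum_{i\in S}(1-W_i)\lesssim k/t+1=o(p_n)$, and Lemma~\ref{lem:upper} gives $\PP(\Omega)\to1$. Hence $\EE\Delta\sim R$ by \eqref{eq:Delta}, and the risk is asymptotic to $\rho\,p_nt(p_n)^q$.

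Next let the common value be $(1-2\epsilon)t(p_n)$, with $0<\epsilon<1/2$. Then $R=(1-2\epsilon)^qp_nt(p_n)^q$, and $\EE\Delta=o(R)$ by \eqref{eq:below}. The risk is asymptotic to $R$. Let $\epsilon\downarrow0$.
\end{proof}

\section{Supporting lemmas}\label{app:lemmas}

\begin{lemma}\label{lem:oracle}
For $0<x\le n$,
$$R_{n,q}(\theta_0)\le\sum_i\min(|\theta_{0,i}|,t(x))^q+2x\,t(x)^{q-2}.$$
If $R_{n,q}(\theta_0)\le x\,t(x)^q$, then also $\sum_i\min(|\theta_{0,i}|,t(x))^q\le R_{n,q}(\theta_0)$.
\end{lemma}
\begin{proof}
Let $d_j=\min(|\theta_0|_{(j)},t(j))^q-\min(|\theta_0|_{(j)},t(x))^q$. For $j\le x$,
$$0\le d_j\le t(j)^q-t(x)^q\le2t(x)^{q-2}\log(x/j),$$
and $\sum_{j\le x}\log(x/j)\le x$. For $j>x$ we have $d_j\le0$. This proves the first assertion. If $d_j<0$, then $j>x$ and $|\theta_0|_{(j)}>t(j)$. In that case the first $j$ terms of $R_{n,q}(\theta_0)$ sum to at least $j\,t(j)^q>x\,t(x)^q$. This proves the second assertion.
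\end{proof}

We repeatedly use the inequality
\begin{equation}\label{eq:cosh}
\bigl|\cosh(\theta y)e^{-\theta^2/2}-1\bigr|\le\theta^2(1+y^2)\cosh(\theta y),
\end{equation}
which follows from $\cosh z-1\le z^2\cosh z$ and $1-e^{-z}\le z$. In the next lemma $\theta$ is one-dimensional, and $\Pi_{\tau,y}$ and $\E_{\tau,y}$ refer to its posterior density $e^{\theta y-\theta^2/2}g_\tau(\theta)/L_\tau(y)$.

\begin{lemma}\label{lem:onedim}
We have
$$B\gtrsim1,\qquad B\phi\asymp\jb y^{-1-\alpha},\qquad V\asymp\jb y^qB,\qquad|b-B|\lesssim B^{1/2}.$$
As $|y|\to\infty$, $b\phi\sim B\phi\sim a|y|^{-1-\alpha}$ and $V\phi\sim a|y|^{q-1-\alpha}$. There is $\tau^\circ\in(0,1/e]$ such that, uniformly in $0\le\tau\le\tau^\circ$ and $y\in\RR$:
\begin{itemize}
\item[(i)] $\log L_\tau=\log(1+\tau b)+O(\tau^\gamma w_\tau)=\log(1+\tau B)+O(\tau^\gamma)$.
\item[(ii)] $m_\tau\ge-C\tau$, $|m_\tau|\le\min(1,Cw_\tau)$ and $|m_\tau-w_\tau|\lesssim\tau^\gamma$.
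\item[(iii)] $\Pi_{\tau,y}(|\theta|>1)=w_\tau+O(\tau^\gamma)$, $\Pi_{\tau,y}(|\theta|\le1)\lesssim1-w_\tau+\jb y^{-2}$, and $\E_{\tau,y}(\theta-y)^2\1\{|\theta|>1\}\lesssim1$.
\item[(iv)] $\E_{\tau,y}|\theta|^q=u_\tau(1+O(\tau^\gamma))\lesssim\jb y^qw_\tau$, $\E_{\tau,y}|\theta|^{2q}\lesssim\jb y^{2q}w_\tau$, and $\E_{\tau,y}|\theta|^{q/2}\lesssim\tau^{(1+\gamma)/2}e^{|y|}+\jb y^qw_\tau$.
\end{itemize}
Moreover, for all $\tau>0$ and $y\in\RR$:
\begin{itemize}
\item[(v)] $\min(\tau,\tau^{-1/\alpha})\lesssim\jb y^{1+\alpha}\psi_\tau(y)\lesssim1+\tau$, $\psi_\tau\lesssim\tau^{-\gamma}$, and $\E_{\tau,y}(\theta-y)^2\lesssim1+|\log\tau|$.
\end{itemize}
\end{lemma}
\begin{proof}
By Condition~\ref{cond:g} and scaling, for all $\tau>0$ and $\theta\ne0$,
\begin{equation}\label{eq:gbounds}
g_\tau(\theta)\lesssim\tau|\theta|^{-1-\alpha},\qquad\bigl|g_\tau(\theta)-a\tau|\theta|^{-1-\alpha}\bigr|\lesssim\tau^{1+\gamma}|\theta|^{-1-\alpha-\beta}.
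\end{equation}
For fixed real $r$ we have $\jb\theta^r\le\jb y^r\jb{\theta-y}^{|r|}$, so that dominated convergence gives
\begin{equation}\label{eq:conv}
\int_{|\theta|>1}|\theta|^r\phi(y-\theta)\,d\theta\ \asymp\ \jb y^r,
\end{equation}
with asymptotic equivalence as $|y|\to\infty$. For $r>-1$ the same is true for the integral over $\RR$. The upper bound remains valid with $\phi^{1/2}$ in place of $\phi$. This proves the statements on $B$ and $V$. By \eqref{eq:cosh}, $|b-B|\lesssim\jb y^2e^{|y|}\lesssim B^{1/2}$, which proves those on $b$.

(i) and (ii). Since $g_\tau$ is an even probability density,
$$L_\tau(y)-1-\tau b(y)=\int\bigl(\cosh(\theta y)e^{-\theta^2/2}-1\bigr)\bigl(g_\tau(\theta)-a\tau|\theta|^{-1-\alpha}\bigr)\,d\theta.$$
We split the integral at $|\theta|=1$. By \eqref{eq:gbounds}, \eqref{eq:cosh} and $\alpha+\beta<2$, it is $O(\tau^{1+\gamma}B)$. Further, $\tau|b-B|\lesssim\tau B^{1/2}\le\tau^{1/2}(1+\tau B)$, so that $1+\tau b=(1+\tau B)(1+O(\tau^{1/2}))$. These two estimates give (i). Together with $b\ge b(0)$, $|b|\lesssim B$ and $m_\tau-w_\tau=(1+\tau B)^{-1}-(1+\tau b)^{-1}$, they give (ii).

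(iii). By (i), $L_\tau=(1+\tau B)(1+O(\tau^\gamma))$. By \eqref{eq:gbounds}, the integral of $e^{\theta y-\theta^2/2}g_\tau$ over $|\theta|>1$ is $\tau B(1+O(\tau^\gamma))$. By symmetry and \eqref{eq:cosh}, its integral over $|\theta|\le1$ is at most $1+C\tau B^{1/2}$. As $B^{-1/2}\lesssim\jb y^{-2}$, the first two assertions follow. For the third, $z^2\phi(z)\lesssim\phi(z)^{1/2}$, and so \eqref{eq:gbounds} and \eqref{eq:conv} give the bound $C\tau B/L_\tau\lesssim1$.

(iv). The first two assertions follow from (i), \eqref{eq:gbounds} and \eqref{eq:conv}, because $q-1-\alpha-\beta>-1$. For the third, put $r=(\alpha+\beta)/2$. Then $r<\min(\alpha,q/2)$ and $|\theta|^{q/2}\le|\theta|^r\1\{|\theta|\le1\}+|\theta|^q$. The posterior mean of the first term is at most $Ce^{|y|}\int|\theta|^rg_\tau\lesssim e^{|y|}\tau^{r/\alpha}$, and $r/\alpha=(1+\gamma)/2$.

(v). Condition~\ref{cond:g} gives $g_\tau(\theta)\lesssim\tau^{-\gamma}|\theta|^{\beta-1}$ for $\theta\ne0$, and $g_\tau(\theta)\gtrsim\min(\tau,\tau^{-1/\alpha})|\theta|^{-1-\alpha}$ for $|\theta|>1$. With \eqref{eq:conv}, these give $\psi_\tau\lesssim\tau^{-\gamma}$ and the lower bound on $\psi_\tau$. Splitting at $|\theta|=1$ and using \eqref{eq:gbounds} and \eqref{eq:conv}, we find $\phi^{1/2}*g_\tau\lesssim(1+\tau)\jb y^{-1-\alpha}$. This gives the remaining upper bound on $\psi_\tau$, and also
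$$\E_{\tau,y}\,e^{(\theta-y)^2/4}\lesssim\frac{(\phi^{1/2}*g_\tau)(y)}{\psi_\tau(y)}\lesssim\frac{1+\tau}{\min(\tau,\tau^{-1/\alpha})}.$$
Jensen's inequality completes the proof.
\end{proof}

\begin{lemma}\label{lem:null}
As $\tau\downarrow0$,
$$\E_0m_\tau\sim-\frac{2a}\alpha\,\tau\zeta_\tau^{-\alpha},\qquad\E_0u_\tau\sim\frac{2a}{q-\alpha}\,\tau\zeta_\tau^{q-\alpha}.$$
For $0<\tau\le\tau^\circ$ and fixed $r>\alpha$,
$$\E_0w_\tau\lesssim\tau,\qquad\E_0w_\tau^2\lesssim\tau\zeta_\tau^{-\alpha},\qquad\E_0\jb y^rw_\tau\lesssim\tau\zeta_\tau^{r-\alpha}.$$
\end{lemma}
\begin{proof}
Write $\zeta=\zeta_\tau$. By Lemma~\ref{lem:onedim},
\begin{equation}\label{eq:wphi}
w_\tau\phi\lesssim\min\{\tau\jb y^{-1-\alpha},\phi\},\qquad\sup_{|y|\le\zeta/2}w_\tau(y)\lesssim\tau^{3/4}.
\end{equation}
Also $\int_{|y|>2\zeta}\jb y^r\phi(y)\,dy=O(\tau^2)$. The three upper bounds follow, by splitting the second integral at $|y|=\zeta/2$ and the third at $|y|=2\zeta$.

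For fixed $z$, $\tau B(\zeta z)$ tends to $0$ if $|z|<1$ and to $\infty$ if $|z|>1$. In $\E_0u_\tau=\tau\int V\phi/(1+\tau B)$ the region $|y|>2\zeta$ contributes $O(\tau^2)$. On its complement, the substitution $y=\zeta z$ and dominated convergence give
$$\E_0u_\tau\sim a\tau\zeta^{q-\alpha}\int_{-1}^1|z|^{q-1-\alpha}\,dz.$$
Next, $\E_0[\cosh(\theta y)e^{-\theta^2/2}]=1$ for every $\theta$. Hence $\E_0b=0$ by Fubini's theorem, which applies by \eqref{eq:cosh}. Since $m_\tau=\tau b-\tau bm_\tau$, we get $\E_0m_\tau=-\tau\int bm_\tau\phi$. By \eqref{eq:wphi} the region $|y|\le\zeta/2$ contributes $O(\tau^{3/4})$ to this integral. On its complement, the same substitution and dominated convergence give $(1+o(1))\,a\zeta^{-\alpha}\int_{|z|>1}|z|^{-1-\alpha}\,dz$.
\end{proof}

\begin{lemma}\label{lem:shift}
If $0<\tau\le\tau^\circ$, $|\mu|\le\zeta_\tau/4$, and $f$ is even with $|f|\le\jb y^4w_\tau$, then
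$$|\E_\mu f-\E_0f|\lesssim\mu^2\tau^{1/4}.$$
\end{lemma}
\begin{proof}
As $f$ is even, $\E_\mu f=\int f(y)\cosh(\mu y)e^{-\mu^2/2}\phi(y)\,dy$. By \eqref{eq:wphi}, $w_\tau\phi\lesssim\sqrt{\tau\phi}$. With \eqref{eq:cosh} and $|\mu y|\le2\mu^2+y^2/8$ we obtain
$$|\E_\mu f-\E_0f|\lesssim\mu^2\sqrt\tau\int\jb y^6e^{|\mu y|-y^2/4}\,dy\lesssim\mu^2\sqrt\tau\,e^{2\mu^2}\le\mu^2\tau^{1/4}.\qedhere$$
\end{proof}

\begin{thebibliography}{99}
\bibitem{ABDJ} {\sc Abramovich, F., Benjamini, Y., Donoho, D.~L., and Johnstone, I.~M.} Adapting to unknown sparsity by controlling the false discovery rate. {\em Ann. Statist. 34} (2006), 584--653.
\bibitem{BCV} {\sc Banerjee, S., Castillo, I., and Villers, F.} Multiple testing with the horseshoe. arXiv:2606.30375, 2026.
\bibitem{BN} {\sc Belitser, E., and Nurushev, N.} Needles and straw in a haystack: Robust confidence for possibly sparse sequences. {\em Bernoulli 26} (2020), 191--225.
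\bibitem{CPS} {\sc Carvalho, C.~M., Polson, N.~G., and Scott, J.~G.} The horseshoe estimator for sparse signals. {\em Biometrika 97} (2010), 465--480.
\bibitem{CM} {\sc Castillo, I., and Mismer, R.} Empirical Bayes analysis of spike and slab posterior distributions. {\em Electron. J. Statist. 12} (2018), 3953--4001.
\bibitem{CV} {\sc Castillo, I., and van der Vaart, A.~W.} Needles and straw in a haystack: Posterior concentration for possibly sparse sequences. {\em Ann. Statist. 40} (2012), 2069--2101.
\bibitem{DJ} {\sc Donoho, D.~L., and Johnstone, I.~M.} Minimax risk over $\ell_p$-balls for $\ell_q$-error. {\em Probab. Theory Related Fields 99} (1994), 277--303.
\bibitem{DJHS} {\sc Donoho, D.~L., Johnstone, I.~M., Hoch, J.~C., and Stern, A.~S.} Maximum entropy and the nearly black object. {\em J. R. Stat. Soc. Ser. B 54} (1992), 41--81.
\bibitem{GC} {\sc Ghosh, P., and Chakrabarti, A.} Asymptotic optimality of one-group shrinkage priors in sparse high-dimensional problems. {\em Bayesian Analysis 12} (2017), 1133--1161.
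\bibitem{Han} {\sc Han, D.} Higher-order risk comparisons of oracle-calibrated global--local priors. arXiv:2610.24352, 2026.
\bibitem{JZ09} {\sc Jiang, W., and Zhang, C.-H.} General maximum likelihood empirical Bayes estimation of normal means. {\em Ann. Statist. 37} (2009), 1647--1684.
\bibitem{JZ13} {\sc Jiang, W., and Zhang, C.-H.} Adaptive threshold estimation by FDR. arXiv:1312.7840, 2013.
\bibitem{Joh} {\sc Johnstone, I.~M.} Minimax Bayes, asymptotic minimax and sparse wavelet priors. In {\em Statistical Decision Theory and Related Topics V}, Springer, 1994, pp.~303--326.
\bibitem{JS} {\sc Johnstone, I.~M., and Silverman, B.~W.} Needles and straw in haystacks: Empirical Bayes estimates of possibly sparse sequences. {\em Ann. Statist. 32} (2004), 1594--1649.
\bibitem{PC} {\sc Paul, S., and Chakrabarti, A.} Posterior contraction rate and asymptotic Bayes optimality for one-group shrinkage priors in sparse normal means problem. arXiv:2211.02472, 2022.
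\bibitem{Song} {\sc Song, Q.} Bayesian shrinkage towards sharp minimaxity. {\em Electron. J. Statist. 14} (2020), 2714--2741.
\bibitem{SC} {\sc Su, W., and Cand\`es, E.} SLOPE is adaptive to unknown sparsity and asymptotically minimax. {\em Ann. Statist. 44} (2016), 1038--1068.
\bibitem{PKV} {\sc van der Pas, S.~L., Kleijn, B.~J.~K., and van der Vaart, A.~W.} The horseshoe estimator: Posterior concentration around nearly black vectors. {\em Electron. J. Statist. 8} (2014), 2585--2618.
\bibitem{PSV} {\sc van der Pas, S., Szab\'o, B., and van der Vaart, A.} Adaptive posterior contraction rates for the horseshoe. arXiv:1702.03698, 2017.
\bibitem{PSVuq} {\sc van der Pas, S., Szab\'o, B., and van der Vaart, A.} Uncertainty quantification for the horseshoe (with discussion). {\em Bayesian Analysis 12} (2017), 1221--1274.
\bibitem{ZR} {\sc Zhai, P.~S., and Ro\v{c}kov\'a, V.} Horseshoe predictive inference. arXiv:2604.16661, 2026.
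\bibitem{Zhang} {\sc Zhang, C.-H.} Minimax $\ell_q$ risk in $\ell_p$ balls. {\em IMS Collections 8} (2012), 78--89.
\end{thebibliography}
\end{document}
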